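\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Tor{\mathbb T}\def\E{\mathbb E}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cZ{\mathcal Z}
\def\cF{\mathcal F}\def\cJ{\mathcal J}\def\fm{\mathfrak m}\def\bw{\mathbf w}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Slow diffusion in the sawtooth map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sawtooth map is a piecewise linear version of the standard map. It is hyperbolic for every positive value of its parameter $K$, and its momentum diffuses. For small $K$ the diffusion is slowed down by cantori, and in 1989 Dana, Murray and Percival found, numerically and from a Markov model, that the diffusion coefficient $D(K)$ scales as $K^{5/2}$. We prove that $K^{-5/2}D(K)$ converges to a finite positive limit as $K\to0$, and we express the limit through fluxes across the cantori. The proofs use an exact description of the returns to a thin strip around the discontinuity, a martingale decomposition, and Poincar\'e inequalities that are uniform in $K$.
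\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model}
We consider a rotor with angle $x\in\R/\Z$ and momentum $p\in\R$ that is kicked periodically by a force with a sawtooth profile. Its evolution is given by the map
\[
T(x,p)=\bigl(x+p+Ks(x),\ p+Ks(x)\bigr),\qquad s(x)=x-\lfloor x\rfloor-\tfrac12,
\]
where $K>0$. This map preserves the area $\mu$ on the cylinder. It commutes with the shift $p\mapsto p+1$, so it also acts on the torus $\Tor=\R^2/\Z^2$. We write $(x_n,p_n)=T^n(x,p)$ and lift the angles to $\R$ so that $p_n=x_n-x_{n-1}$. The orbits are then the solutions of
\begin{equation}\label{orbit}
(\cL x)_n:=(2+K)x_n-x_{n+1}-x_{n-1}=K\bigl(\lfloor x_n\rfloor+\tfrac12\bigr).
\end{equation}

The derivative of $T$ is a constant hyperbolic matrix. By a theorem of Chernov \cite{C} on piecewise linear hyperbolic automorphisms of the torus, for every $K>0$ there are $C_K>0$ and $\vartheta_K<1$ such that
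\begin{equation}\label{mix}
\Bigl|\int_\Tor F\,(G\circ T^n)\,d\mu-\int_\Tor F\,d\mu\int_\Tor G\,d\mu\Bigr|\le C_K\vartheta_K^n\|F\|_{C^1}\|G\|_{C^1}.
\end{equation}
In particular, $T$ is ergodic on $\Tor$; see also \cite{V}. This is the only dynamical result that we quote, and we need no information on $C_K$ or $\vartheta_K$. It implies that the \emph{diffusion coefficient}
\[
D(K)=\lim_{n\to\infty}\frac1{2n}\int_\Tor(p_n-p_0)^2\,d\mu
\]
exists. Our subject is the behavior of $D(K)$ in the integrable limit $K\to0$.

\subsection{Hits and excursions}
Define $h>0$ by $2\cosh h=2+K$ and put
\[
\lambda=e^h,\qquad g=\tanh(h/2),\qquad N=\lceil1/h\rceil .
\]
The eigenvalues of $DT$ are $\lambda^{\pm1}$. As $K\to0$, the numbers $h$, $2g$ and $1/N$ are all asymptotic to $\sqrt K$.

Let $\|x\|$ be the distance from $x$ to $\Z$, and let $\Sigma=\{\|x\|\le g/2\}$. We call the points of $\Sigma$, and the times at which an orbit visits $\Sigma$, \emph{hits}. The piece of an orbit between consecutive hits $n<n'$ is an \emph{excursion}. Its \emph{slope} is $(b'-b)/(n'-n)$, where $b,b'$ are the integers nearest to $x_n,x_{n'}$. By ergodicity, almost every orbit is a doubly infinite string of excursions.

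\subsection{Random walk approximation}
The following argument is only a heuristic. Independent kicks would give $D=K^2/24$. However, the system needs about $N$ iterations to forget its past. During this time the angle moves almost by a rigid rotation, so the kicks nearly cancel, and their sum is typically of order $K$, up to logarithms. A random walk that makes a step of size $K$ every $N$ units of time has diffusion coefficient of order $K^2/N\approx K^{5/2}$.

This picture omits two things. Successive steps remain correlated as $K\to0$, because there is no separation of time scales. Also, the kicks do not cancel near resonances, where the momentum makes jumps of all sizes between $K$ and $\sqrt K$.

\section{Statement of results}

\subsection{The diffusion coefficient}
The exponent suggested above is nevertheless correct.

\begin{theorem}\label{main}
There is a constant $0<D_*<\infty$ such that
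\[
D(K)=(D_*+o(1))\,K^{5/2}\qquad\text{as }K\to0^+ .
\]
\end{theorem}

No values of $K$ are excluded.

\subsection{Resistances in series}
Let $\rho<\rho'$ be rational. An \emph{upcrossing} of $(\rho,\rho')$ is a string of consecutive excursions such that the first has slope $\le\rho$, the last has slope $\ge\rho'$, and all the others have slopes in $(\rho,\rho')$. Downcrossings are defined symmetrically. The \emph{flux} $\Phi(\rho,\rho')$ is the area of the set of hits in the cylinder at which an upcrossing ends.

Let $\dots<\rho_0=0<\rho_1<\dots$ be the fractions with denominators at most $N$, and let $q_j$ be the denominator of $\rho_j$. The interval $[0,1)$ contains $n_K\sim3/(\pi^2K)$ of them. We regard $1/\Phi(\rho_j,\rho_{j+L})$ as the resistance of a layer made of $L$ Farey intervals. The next theorem says that the resistances of thick layers add up.

\begin{theorem}\label{ohm}
Let $j$ be uniformly distributed in $\{0,\dots,n_K-1\}$. For each $L\ge1$ the random variable $K^{-3/2}\Phi(\rho_j,\rho_{j+L})$ converges in distribution, as $K\to0$, to a limit $\varphi_L$. Moreover,
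\[
\lim_{B\to\infty}\ \limsup_{L\to\infty}\ \Bigl|\,\E\min\Bigl\{B,\frac{3}{\pi^2L\varphi_L}\Bigr\}-\frac1{D_*}\Bigr|=0 .
\]
\end{theorem}

The proof represents $\varphi_L$ as a series of areas of explicit polygons.

\subsection{Comparison to earlier work}
For integer $K$ the kicks are uncorrelated and $D(K)=K^2/24$, see \cite{CaM}. For small $K$ the sawtooth map is a basic test of the theory of transport through cantori of MacKay, Meiss and Percival \cite{MMP,Me}, since its cantori and resonances can be computed \cite{A,P,PV,CM}. That theory treats the transitions between resonances as a Markov chain. Dana, Murray and Percival \cite{DMP} obtained the exponent $5/2$ from such a model and from simulations; see also \cite{CDMMP}. The same exponent was later observed numerically in other discontinuous twist maps \cite{BCRHL}. We do not know of an earlier proof of an upper or a lower bound of this order. We make no Markov assumption.

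The bound \eqref{mix} gives no control as $K\to0$. Diffusion limits for slow--fast hyperbolic systems, such as those in \cite{CD,BDZ}, rely on a fast motion whose expansion stays strong in the limit. Here $\lambda\to1$ while the discontinuity persists, so the usual one-step expansion estimate, and the growth lemma derived from it, are not available.

Several of our tools are known. The ordered orbits and the devil's staircase used below come from \cite{A,P,CM}. The martingale decomposition is Gordin's \cite{G}. Section~\ref{sscoup} uses the standard pair technique of Chernov and Dolgopyat \cite{CD}, in which measures on two unstable curves are paired along stable manifolds and the orbits passing near singularities are estimated separately. The chains in Section~\ref{sschain} are a quantitative form of the Hopf argument with singularities \cite{SC,LW}. Section~\ref{sslevel} uses Maz'ya's method of level sets \cite{Ma}.

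\section{Plan of the proofs}

\subsection{General strategy}
We correct the momentum to a function $H$ whose values along an orbit form a martingale. Then $2D$ is the mean square of the increments of $H$, which we regard as an energy. We show that this energy controls the oscillation of $H$ on pieces of $\Sigma$ of height $K$.

There are about $1/K$ such pieces in a period, each of area about $K^{3/2}$. So the oscillation of $H$ on a typical piece is at most of order
\begin{equation}\label{kappa}
\kappa=D^{1/2}K^{-1/4}.
\end{equation}
Since $H$ increases by one over a period, we get $\kappa\ge cK$. On the other hand, an exact identity expresses $D$ through the values of $H$ at the ends of crossings, and gives $D\le C\kappa K^{3/2}$. Hence $D\asymp K^{5/2}$. The same identity, applied to thick layers, yields the limit.

\subsection{Precise definitions}
From now on $K$ is small. The letters $c,C$ denote positive absolute constants, and $c_A,C_A$ may depend on $A$ but not on $K$. We put $\Lambda=\lambda^N\in[e,3]$ and note that $K=2g\sinh h$. The eigenvectors of $DT$ are
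\[
\mathbf e_u=(1,1-\lambda^{-1}),\qquad \mathbf e_s=(1,1-\lambda).
\]
Translating a point by $\alpha\mathbf e_u+\beta\mathbf e_s$ changes $x_j$ by $\alpha\lambda^j+\beta\lambda^{-j}$, as long as the intervening integer parts do not change. Let $\Gamma=\Z+\{0,\pm g/2\}$. We ignore the null set of orbits that meet $\Gamma$. On the remaining orbits, \eqref{orbit} is invariant under $x_n\mapsto-x_n$ and under the time reversal $x_n\mapsto-x_{-n}$.

\medskip\noindent{\bf Gaps.}
The \emph{velocity} of a point is $v=(x_1-x_{-1})/2=p+Ks(x)/2$. It is preserved by the time reversal, and we have $|v-p|\le K/4$ and $d\mu=dx\,dv$. The function
\[
P(\omega)=K\sum_{j\ge1}\lambda^{-j}\bigl(\lfloor j\omega\rfloor+\tfrac12\bigr)
\]
increases by jumps only, and $P(\omega+1)=P(\omega)+1$. A fraction $\rho$ with reduced denominator $q$ defines the \emph{gap} $I_\rho=[P(\rho-0),P(\rho)]$, of length $K/(e^{qh}-1)$. We denote its center by $c_\rho$.

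We call $\rho$ and its gap \emph{wide} if $qh\le1/100$. The other gaps are shorter than $100K$. Consecutive wide gaps are at least $49K$ apart, because the gap of the mediant lies between them. Let $O$ be the complement of the union of the wide gaps. Define the \emph{reduced velocity} and the \emph{depth} by
\[
\xi(v)=K^{-1}\int_0^v1_O(t)\,dt,\qquad\dep(v)=K^{-1}\dist(v,O).
\]
For a hit, $\xi$ and $\dep$ refer to its velocity. A \emph{box} is a set $B=\Sigma\cap\{a\le p\le a+K\}$; it has area $gK\asymp K^{3/2}$. The separation of wide gaps shows that, for $t\ge1$,
\begin{equation}\label{cover}
\{y\in\Sigma\colon|\xi(y)-\xi_0|\le t,\ \dep(y)\le t\}\ \text{ is covered by $Ct^2$ boxes.}
\end{equation}

\medskip\noindent{\bf Markers.}
The \emph{markers} are the endpoints of the gaps $I_{\rho_j}$, together with the multiples of $1/\lceil1/K\rceil$ that lie in $O$. They have depth zero. Two consecutive markers are either at most $K$ apart or the two ends of a wide gap. Since $|I_{\rho_j}|\ge K/2$, every unit interval of values of $\xi$ contains at most $C$ markers. A marker $a$ is \emph{$A$-regular} if, for all $t\ge1$, every wide gap on which $|\xi-\xi(a)|\le t$ has $qh\ge t^{-3/5}/A$. We put
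\[
R(a,A)=\Sigma\cap\{|p-a|\le AK\}.
\]

\medskip\noindent{\bf Leaves.}
For $n\ge0$, the \emph{leaf} $W_n(z)$ is the maximal open segment through $z$, parallel to $\mathbf e_u$, on which $x_j\notin\Gamma$ for all $j<n$. By the Borel--Cantelli lemma it exists for almost every $z$. The map $T^n$ sends it affinely onto $W_0(T^nz)$. The partitions into leaves generate an increasing filtration $\cF_n=T^{-n}\cF_0$. The conditional expectation $\E_n$ is the average over $W_n$ with respect to length.

\subsection{Key technical results}
Consider an excursion whose slope $\rho$ has denominator $q$. Its duration is $\ell q$ for some $\ell\ge1$. Put
\[
\gamma=qh,\qquad Z=\coth(\gamma/2),\qquad w=4(v-c_\rho)/K,
\]
so that $I_\rho=\{|w|\le Z-1\}$. Let $w_0,w_\ell$ be the values of $w$ at the initial and final hits. Let $\zeta_0,\zeta_\ell\in[-1,1]$ be the values of $2(x-b)/g$ there, where $b$ is the nearest integer.

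\begin{proposition}[Excursions]\label{exc}
\mbox{}

{\rm(a)} $|w_0|,|w_\ell|\le Z+1$, that is, both velocities are within $K/2$ of $I_\rho$.

{\rm(b)} If $\ell=1$, then $|w_\ell-w_0|\le4$. If $\ell\ge2$, then $|w_\ell+w_0|\le4$.

{\rm(c)} Let $\rho$ be wide and $|w_0|\ge3Z/4$. If $\ell=1$, then $\zeta_0\sgn w_0\le-1/3$ and $\zeta_1\sgn w_0\ge1/3$. If $\ell\ge2$, then $\ell q\ge N/4$.
\end{proposition}

Thus, from one hit to the next, the velocity either moves by at most $K$ or is reflected across a gap.

\begin{proposition}[Speed limit]\label{speed}
Let $y\in\Sigma$ and $t\ge1$. All hits $T^jy$ with $|j|\le tN$ satisfy $|\xi-\xi(y)|\le Ct$. If $\dep(y)\le t$, then there are at most $Ct^3$ such hits, and their depth is at most $Ct$.
\end{proposition}

\begin{proposition}[Corrected momentum]\label{corr}
There is a function $H$ on the cylinder, constant on the leaves $W_0$, such that $H-p\in L^2(\Tor)$ and $\Delta=H\circ T-H$ satisfies $\E_0\Delta=0$. We have $2D=\int_\Tor\Delta^2\,d\mu$.
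\end{proposition}

For a marker $a$, let $\fm(a)$ be the smallest median of $H$ on $R(a,1)$. Then $\fm(a+1)=\fm(a)+1$.

\begin{proposition}[Poincar\'e inequalities]\label{poin}
One can assign numbers $e(a)=e(a+1)\ge0$ to the markers so that the following hold.

{\rm(a)} $\sum_{0\le a<1}e(a)^2\le CDK^{-3/2}$.

{\rm(b)} For consecutive markers, $|\fm(a')-\fm(a)|\le C\bigl(e(a)+e(a')\bigr)$.

{\rm(c)} If $A\ge1$ and $a$ is $A$-regular, then for every measurable $E\subset R(a,2A)$
\[
\int_E|H\circ T-\fm(a)|\,d\mu\le C_A\,e(a)\,K\mu(E)^{1/3}.
\]
\end{proposition}

Part (b) holds everywhere and gives the lower bound on $D$. Part (c) holds at most markers, but it controls sets of arbitrarily small area, which is what the upper bound requires.

Propositions~\ref{exc} and \ref{speed} are proved in Section~\ref{sgeom}, and Proposition~\ref{poin} in Sections~\ref{smart} and \ref{spoin}. The theorems are derived in Section~\ref{slim}. Proposition~\ref{corr} concerns a fixed $K$ and is proved in the Appendix.

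\section{Geometry of excursions}\label{sgeom}

\subsection{Comparison with ordered orbits}
The operator $\cL$ obeys the maximum principle: if $\cL y\ge0$ inside an interval of integers and $y\ge0$ at its ends, then $y\ge0$ throughout. Also, $\cL$ maps the probability kernel $g\lambda^{-|n|}$ to $K\delta_0$. Define
\[
f_\omega(\theta)=g\sum_{j\in\Z}\lambda^{-|j|}\bigl(\lfloor\theta+j\omega\rfloor+\tfrac12\bigr).
\]
Then $X_n=f_\omega(n\omega+\theta)$ solves $(\cL X)_n=K(\lfloor n\omega+\theta\rfloor+\frac12)$. The function $f_\omega$ is nondecreasing, and $f_\omega(\theta+1)=f_\omega(\theta)+1$. Pairing $j$ with $-j$ gives
\begin{equation}\label{hull}
f_\omega(0)=-f_\omega(-0)=\frac g2+g\sum_{j\ge1,\ j\omega\in\Z}\lambda^{-j}.
\end{equation}

\begin{lemma}\label{chord}
Let $n<n'$ be consecutive hits with nearest integers $b,b'$, and let $l$ be the affine function with $l(n)=b$ and $l(n')=b'$. Then $\lfloor x_j\rfloor\le l(j)\le\lfloor x_j\rfloor+1$ for $n<j<n'$.
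\end{lemma}

\begin{proof}
Suppose that $\lfloor x_j\rfloor>l(j)$ for some $j$. For an irrational $\omega$ close to the slope of $l$,
\[
\theta:=\max_{n<j<n'}(\lfloor x_j\rfloor-j\omega)>\max\{b-n\omega,\ b'-n'\omega\}.
\]
Let $X_j=f_\omega(j\omega+\theta)$. Then $\cL x\le\cL X$ between $n$ and $n'$. By \eqref{hull}, $X_n\ge b+g/2\ge x_n$, and likewise at $n'$. Hence $x\le X$. At an index $j$ where the maximum is attained we get $x_j\le f_\omega(\lfloor x_j\rfloor)=\lfloor x_j\rfloor+g/2$. So $j$ is a hit, a contradiction. The second inequality follows by the symmetry $x\mapsto-x$.
\end{proof}

\subsection{Reduced equations}
Consider an excursion with $n=b=0$ and $n'=\ell q$. Put
\[
X_j^+=f_\rho(j\rho),\qquad X^-_j=f_\rho(j\rho-0),\qquad Y=\tfrac12(X^++X^-).
\]
Then $Y$ is the convolution of $g\lambda^{-|j|}$ with the odd sequence $d_j$ equal to $j\rho$ if $q\mid j$ and to $\lfloor j\rho\rfloor+\frac12$ otherwise. Therefore $Y_{iq}=iq\rho$ and
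\[
\tfrac12(Y_{iq+1}-Y_{iq-1})=K\sum_{j\ge1}\lambda^{-j}d_j=c_\rho .
\]
Let $y=x-Y$. For $0\le i\le\ell$ put $\zeta_i=2y_{iq}/g$ and $\sigma_i=\sgn\zeta_i$, and let $w_i$ be the value of $w$ at time $iq$. By Lemma~\ref{chord}, on $[0,\ell q]$ we have $(\cL y)_j=0$ if $q\nmid j$, and $(\cL y)_{iq}=K\sigma_i/2$. Solving the homogeneous equation between multiples of $q$ gives
\[
y_{iq\pm1}-y_{iq}\cosh h=\frac K4\,\frac{\zeta_{i\pm1}-\zeta_i\cosh\gamma}{\sinh\gamma}.
\]
Also $\frac12(y_{j+1}-y_{j-1})=\pm\bigl(y_{j\pm1}-y_j\cosh h+\frac12(\cL y)_j\bigr)$. Hence, for $0\le i<\ell$,
\begin{equation}\label{red}
w_i=\frac{\zeta_{i+1}-\zeta_i\cosh\gamma}{\sinh\gamma}+\sigma_i,\qquad
w_{i+1}=\frac{\zeta_{i+1}\cosh\gamma-\zeta_i}{\sinh\gamma}-\sigma_{i+1}.
\end{equation}
In particular,
\begin{equation}\label{rec}
\zeta_{i+1}-2\zeta_i\cosh\gamma+\zeta_{i-1}=-2\sigma_i\sinh\gamma\qquad(0<i<\ell).
\end{equation}
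By the definition of an excursion,
\begin{equation}\label{dom}
|\zeta_0|,|\zeta_\ell|\le1,\qquad|\zeta_i|>1\quad(0<i<\ell).
\end{equation}

\begin{lemma}\label{conv}
Every solution of \eqref{red} and \eqref{dom} with $\sigma_i=\sgn\zeta_i=\pm1$ comes from an excursion of slope $\rho$ and duration $\ell q$.
\end{lemma}

\begin{proof}
Reconstruct $y$ from the $\zeta_i$ by solving $\cL y=0$ between multiples of $q$, and put $x=Y+y$. Then $\cL X^-\le\cL x\le\cL X^+$ inside $[0,\ell q]$, and the maximum principle gives $X^-\le x\le X^+$. By \eqref{hull} and monotonicity, $g/2<f_\rho(0)\le1/2$. If $q\nmid j$, then $x_j-\lfloor j\rho\rfloor$ lies in $[f_\rho(0),1-f_\rho(0)]$. If $q\mid j$, then $|x_j-j\rho|\le1/2$. Thus $x$ solves \eqref{orbit} and has no hits strictly between $0$ and $\ell q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exc}]
Let $\ell=1$. Since $(1+\cosh\gamma)/\sinh\gamma=Z$, part (a) follows from \eqref{red}. So does (b), because $w_1-w_0=(\zeta_0+\zeta_1)/Z-\sigma_0-\sigma_1$. In (c) we use $Z\sinh\gamma\ge2$ and $\gamma\le1/100$ to get
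\[
(\zeta_1-\zeta_0)\sgn w_0\ge\tfrac32-\sinh\gamma-(\cosh\gamma-1)\ge\tfrac43,
\]
which gives the claim.

Let $\ell\ge2$. By symmetry we may assume $\zeta_1>1$. Let $\ell'$ be the first positive index with $\zeta_{\ell'}\le1$. By \eqref{rec}, $Z-\zeta_i=u(i\gamma)$ for $0\le i\le\ell'$, where $u(t)$ is a linear combination of $e^{\pm t}$. We have $u\ge Z-1>0$ at both ends of $[0,\ell'\gamma]$, and $u<Z-1$ at the intermediate nodes. So $u$ is neither monotone nor negative, and therefore $u(t)=a\cosh(t-t_0)$ with $a>0$. It follows that
\[
u(\ell'\gamma)<e^\gamma u((\ell'-1)\gamma)<e^\gamma(Z-1)=Z+1 .
\]
Thus $|\zeta_{\ell'}|\le1$ and $\ell'=\ell$. With $t_1=\ell\gamma-t_0$, equations \eqref{red} become
\[
w_0=a\sinh t_0-1+\sigma_0,\qquad w_\ell=-a\sinh t_1+1-\sigma_\ell .
\]
Here $t_0,t_1>0$ and $a\cosh t_i\le Z+1$, which proves (a).

Define $t_*>0$ by $a\cosh t_*=Z-1$. The function $u$ crosses the level $Z-1$ in the first and in the last step, so $t_0,t_1\in[t_*,t_*+\gamma]$. Hence
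\[
|a\sinh t_0-a\sinh t_1|\le(e^\gamma-1)\,a\cosh t_*=2,
\]
which proves (b). In (c) we have $Z\ge200$ and $\tanh t_0\ge(3Z/4-2)/(Z+1)>1/2$, so $\ell qh>t_0>1/2$.
\end{proof}

\subsection{Speed limit}
\begin{proof}[Proof of Proposition~\ref{speed}]
By time reversal it suffices to consider the excursions between times $0$ and $tN$. An excursion whose slope is not wide lasts at least $N/200$ and changes $v$ by at most $101K$. So there are at most $Ct$ of them, and the remaining excursions form at most $Ct$ runs. Two consecutive excursions share a hit, whose velocity is within $K/2$ of both gaps. Hence the slope is constant in each run, and $\xi$ changes by at most one during the run. This proves the first claim.

Let $\dep(y)\le t$. A run begins at $y$ or at the end of an excursion whose slope is not wide. In both cases it begins at depth at most $t$, so $|w|\ge Z-1-4t$ there.

If $Z\le400t$, then the depth in the run is at most $100t$, and the run has at most $Ct^2$ excursions because $qh\ge2/Z$.

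If $Z>400t$, then by Proposition~\ref{exc}(b) the first $Z/32$ excursions of the run start with $|w|\ge3Z/4$. By Proposition~\ref{exc}(b,c), no two consecutive ones have $\ell=1$, and those with $\ell\ge2$ last at least $N/4$. So at most $8t+1<Z/32-1$ of them fit into the time $tN$. The run thus has at most $9t$ excursions, and its depth is at most $10t$.
\end{proof}

\subsection{Close approaches to the singularities}

\begin{lemma}[One approach]\label{one}
Let $t\ge1$, $r>0$, and let $B$ be a box on which $\dep\le t$. Then
\[
\mu\{z\in B\colon\dist(x_j,\Gamma)\le rg\text{ for some }|j|\le tN\}\le Ct^5r\,\mu(B).
\]
\end{lemma}

\begin{proof}
We may assume $r\le1/4$. By Proposition~\ref{speed} and \eqref{cover}, the sets $T^jB\cap\Sigma$, $|j|\le tN$, lie in $Ct^2$ boxes and overlap with multiplicity at most $Ct^3$. By the invariance of $\mu$,
\begin{equation}\label{inside}
\sum_{|j|\le tN}\mu\{z\in B\colon T^jz\in\Sigma,\ \dist(x_j,\Gamma)\le rg\}\le Ct^5r\,\mu(B).
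\end{equation}
It remains to treat the points that belong to none of these sets but satisfy $g/2<\|x_j\|\le g/2+rg$ for some $j\ne0$. Translate such a point by $\pm rg\lambda^{-|j|}\mathbf e_u$ if $j>0$, or by $\pm rg\lambda^{-|j|}\mathbf e_s$ if $j<0$, with the sign that moves $x_j$ toward the nearest integer. No integer part between the times $0$ and $j$ changes, and the point stays in $\Sigma$. The new point is counted in the $j$th term of \eqref{inside}, for $B$ or for an adjacent box. Summing over $j$ and over the two signs completes the proof.
\end{proof}

For integers $k\ge3$ let $\Sigma_k=\Sigma\cap\{\dep\le k^2\}$. For $M\ge2$ and $r\le1/32$ let
\[
\Omega=\{\|x_0\|\le4rg\ \text{ and }\ \|x_m\|\le4rg\text{ for some }0<|m|\le MN\}.
\]

\begin{lemma}[Two approaches]\label{two}
Suppose that a box $B$ meets $\Sigma_k$ and that every orbit starting in $B$ has at most $J$ hits at times $|j|\le MN$. Then $\mu(\Omega\cap B)\le Ck^2\Lambda^{2M}2^Jr^2\mu(B)$.
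\end{lemma}

\begin{proof}
We treat $m>0$; negative $m$ are symmetric. First we show that $m\ge cN/k^2$. Consider the excursion that starts at a point of $\Omega\cap B$, where $|\zeta_0|\le1/4$. If its slope is not wide, it lasts at least $N/200$. If its slope is wide and $|w_0|\ge3Z/4$, it lasts at least $N/4$ by Proposition~\ref{exc}(c). In the remaining case the depth is at least $(Z/4-1)/4$, so $Z\le Ck^2$ and $q\ge cN/k^2$.

Divide $B$ into $C\Lambda^{2M}$ cells so that any two points of a cell differ by $\alpha\mathbf e_u+\beta\mathbf e_s$ with $|\alpha|,|\beta|\le g\Lambda^{-M}/8$. Fix a cell. The codes $(\lfloor x_0\rfloor,\dots,\lfloor x_{m-1}\rfloor)$ of its points, $0\le m\le MN$, form a tree. On the points with a given code, $x_m$ varies by at most $g/4$. Call the code \emph{active} if $\|x_m\|\le g/4$ for one of these points; then $m$ is a hit for all of them. Only active codes can have two children, none has more, and a path in the tree contains at most $J$ active codes. So there are fewer than $2^J$ active codes.

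For a fixed code, the map $(x_0,p_0)\mapsto(x_0,x_m)$ is affine with Jacobian $\sinh(mh)/\sinh h\ge m$. Each active code therefore contributes at most $(8rg)^2/m\le Ck^2r^2\mu(B)$ to the measure of $\Omega$.
\end{proof}

\section{Martingale estimates}\label{smart}

\subsection{Local energy}
Put $H_j=H\circ T^j$. For an integer $t\ge1$, let $\tau_t-1$ be the first hit at a time $\ge2tN$. Since $\pm g/2\in\Gamma$, the time $\tau_t$ is a stopping time. The \emph{width} of the leaf $W_{\tau_t}$, that is, the length of its projection to the $x$ axis, is at most $g\lambda^{-2tN}$. For $k\ge3$ define
\begin{gather*}
Q_t=\max_{1\le j\le\tau_t}|H_j-H_1|,\qquad
\chi_k=6\sum_{t\ge k}e^{-t/8}\bigl(\E_{\tau_k}Q_{t+1}^2\bigr)^{1/2},\\
\psi_k=\max_{-kN\le j\le\tau_k}|H_j-H_0|+\chi_k .
\end{gather*}
These are functions on $\Tor$.

\begin{lemma}\label{energy}
$\int_{\Sigma_k\cap\Tor}\psi_k^2\,d\mu\le Ck^7D$.
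\end{lemma}

\begin{proof}
All integrals are taken over one period. Let $F$ be the maximum of $|H_j-H_0|$ over $-kN\le j\le1$, and let $F^*$ be the oscillation of $H_j$ over $-(k+1)N\le j\le1$. Doob's inequality gives $\int(F^*)^2\le CkND$. For $0\le i<N$ we have $F\le F^*\circ T^i$, and the sets $T^i\Sigma_k$ overlap with multiplicity at most $Ck^6$ by Proposition~\ref{speed}. Averaging over $i$ gives $\int_{\Sigma_k}F^2\le Ck^7D$.

The set $\Sigma'=\{y\colon W_1(y)\subset\Sigma_{k+1}\}$ belongs to $\cF_1$ and contains $\Sigma_k$. For $t\ge k$, Doob's inequality gives
\[
\int_{\Sigma'}Q_t^2\le4\sum_{j\ge1}\int_{\Sigma'\cap\{j<\tau_t\}}\Delta^2\circ T^j=4\int\Delta^2(z)\,\nu(z)\,d\mu(z),
\]
where $\nu(z)$ is the number of $j\ge1$ with $T^{-j}z\in\Sigma'$ and $j<\tau_t(T^{-j}z)$. Let $j_0$ be one such index. Each smaller one gives a hit of the orbit of $T^{-j_0}z$ before its time $\tau_t-1$, hence before time $2tN$. By Proposition~\ref{speed}, $\nu\le Ct^6$. So $\int_{\Sigma'}Q_t^2\le Ct^6D$, and Minkowski's inequality gives $\int_{\Sigma'}\chi_k^2\le CD$.
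\end{proof}

For a marker $a$ let $\cZ_k(a)=\Sigma_k\cap\{|\xi-\xi(a)|\le k^2\}$, and define
\[
e_k(a)^2=K^{-3/2}\int_{\cZ_k(a)}\psi_k^2\,d\mu,\qquad e(a)^2=\sum_{k\ge3}k^{-11}e_k(a)^2 .
\]
A point lies in at most $Ck^2$ of the sets $\cZ_k(a)$. So Lemma~\ref{energy} implies Proposition~\ref{poin}(a).

\subsection{Coupling of leaves}\label{sscoup}
Let
\[
V_t=\{z\colon\dist(x_j,\Gamma)\le g\lambda^{-\max(|j|,tN)}\text{ for some }j\in\Z\}.
\]
A hit $y$ is \emph{$k$-good} if $y\notin V_k$ and $|S\cap V_t|\le e^{-t/4}|S|$ for all integers $t\ge k$ and all segments $S\ni y$ parallel to $\mathbf e_u$ of width at most $g\lambda^{-2kN}$. Here $|\cdot|$ denotes length. Note that $y\notin V_k$ forces $S\subset\Sigma$.

Let $B$ be a box that meets $\Sigma_k$. For $B$ and for the adjacent boxes, Lemma~\ref{one} shows that the relative measure of $V_t$, $t\ge k$, is at most $C\sum_{i\ge t}i^{10}\Lambda^{-i}\le Ce^{-t/2}$. The Hardy--Littlewood maximal inequality on the lines parallel to $\mathbf e_u$ now gives
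\begin{equation}\label{good}
\mu\{y\in B\colon y\text{ is not $k$-good}\}\le Ce^{-k/4}\mu(B).
\end{equation}

Two points $y,y'$ are \emph{future mates} if $x_j(y')-x_j(y)=\beta\lambda^{-j}$ for all $j\ge0$, where $|\beta|\le g$. They are \emph{past mates} if $x_j(y')-x_j(y)=\alpha\lambda^j$ for all $j\le0$, where $|\alpha|\le g$.

We discard one more null set. Let $U=H-p$, and choose continuous functions $U_i$ on $\Tor$ with $\|U-U_i\|_{L^1}\le2^{-i}$. Choose $n_i\to\infty$ so that the oscillation of $U_i$ at distance $\lambda^{-n_i}$ tends to zero. On almost every leaf $W_0$ the sequence $H_n$ is a martingale, and
\begin{equation}\label{approx}
\int_{W_0}|U-U_i|\circ T^{n_i}\to0 .
\end{equation}
Good points are required to lie on such leaves.

\begin{lemma}\label{mates}
If $k$-good hits $y,y'$ are future or past mates, then
\[
|H(y)-H(y')|\le\psi_k(y)+\psi_k(y').
\]
\end{lemma}

\begin{proof}
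For past mates, $y\notin V_k$ implies that $T^{-kN}y$ and $T^{-kN}y'$ lie on one leaf $W_0$. So $H_{-kN}(y)=H_{-kN}(y')$, which proves the claim.

Let $y$ and $y'=y+\bw$ be future mates. We write $\sim$ between numbers in the same component of $\R\setminus\Gamma$. Since $y\notin V_k$, we have $x_j(y)\sim x_j(y')$ for $j\ge kN$, so $\tau_k(y)=\tau_k(y')$. Let $W,W'$ be the leaves $W_{\tau_k}$ of these two points. Let $G$ be the set of $u\in W$ such that $u+\bw\in W'$ and $u,u+\bw$ are future mates. Then $y\in G$.

\smallskip\noindent{\bf Claim.} Let $t\ge k$, $u_0\in G$ and $u\in W_{\tau_t}(u_0)\setminus V_t$. If at least one of the points $u+\bw$, $u_0+\bw$ is outside $V_t$, then $u\in G$.

\smallskip
Indeed, $u=u_0+\alpha\mathbf e_u$ with $|\alpha|\le g\lambda^{-2tN}$. For all $j\le tN$ we have $|\alpha|\lambda^j\le g\lambda^{-\max(|j|,tN)}$. So at these times the images of the segment $[u_0+\bw,u+\bw]$ avoid $\Gamma$, as do those of $[u_0,u]$. It follows that $x_j(u+\bw)-x_j(u)=\beta\lambda^{-j}$ for $0\le j\le tN+1$. Since $u\notin V_t$, induction extends this identity to all later $j$ and gives $x_j(u+\bw)\sim x_j(u)$ for $j\ge tN$. Finally, for $tN<j<\tau_k$,
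\[
x_j(u+\bw)\sim x_j(u)\sim x_j(y)\sim x_j(y')\sim x_j(u_0+\bw).
\]
So $u+\bw\in W'$, and the claim is proved.

\smallskip
Taking $t=k$ and $u_0=y$, we get $G\supset W\setminus V_k$, so $|G|\ge|W|/2$. Let $G_t$ be the union of the leaves $W_{\tau_t}$ that meet $G$. By the claim, $G_t\setminus G\subset V_t\cup(V_t-\bw)$. The goodness of $y$ and $y'$, applied to the segments $W$ and $W+\bw$, gives $|G_t\setminus G|\le2e^{-t/4}|W|$.

For $n\ge\tau_k$, write $H_n-H_{\tau_k}$ as the sum over $t\ge k$ of the increments $H_{n\wedge\tau_{t+1}}-H_{n\wedge\tau_t}$. The $t$th increment has integral zero over $G_t$ and is bounded by $2Q_{t+1}$. So its integral over $G$ is minus its integral over $G_t\setminus G$, and the Cauchy--Schwarz inequality gives
\[
\Bigl|\frac1{|G|}\int_GH_n-H_{\tau_k}(y)\Bigr|\le\chi_k(y).
\]
By symmetry, the same holds for $G+\bw$ and $y'$. The points $T^nu$ and $T^n(u+\bw)$, $u\in G$, are at most $\lambda^{-n}$ apart. Since $H_n=p_n+U\circ T^n$, it follows from \eqref{approx} that $\int_GH_{n_i}-\int_{G+\bw}H_{n_i}\to0$. Hence $|H_{\tau_k}(y)-H_{\tau_k}(y')|\le\chi_k(y)+\chi_k(y')$, and the lemma follows.
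\end{proof}

\section{Poincar\'e inequalities}\label{spoin}

\subsection{Chains}\label{sschain}
A pair of hits is a \emph{u-leg} of size $|\alpha|$ if their coordinates $(x_{-1},x_0)$ differ by $(\alpha/\lambda,\alpha)$. It is an \emph{s-leg} of size $|\beta|$ if their coordinates $(x_0,x_1)$ differ by $(\beta,\beta/\lambda)$. Let $\mathsf U^\alpha$ and $\mathsf S^\beta$ be the maps that add these vectors to these coordinates. They are area preserving bijections of the cylinder. For $0\le\alpha,\beta\le g$ they change $v$ by at most $K$.

An s-leg whose ends are not future mates is \emph{cut} at the first time $m\ge1$ at which their integer parts differ. Let $y_*,y_*'$ be the images of the ends under $T^m$. They lie on opposite sides of an integer, and their $x$ coordinates differ by $\delta=|\beta|\lambda^{-m}$. We call $\delta$ the size at the cut. Choose $\alpha=g\Lambda^{-i}$, $i\in\Z$, with $\delta\le\alpha<\Lambda\delta$. We \emph{split} the leg into the three pairs
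\[
(y_*,\mathsf U^\alpha y_*),\qquad(\mathsf U^\alpha y_*,\mathsf U^\alpha y_*'),\qquad(\mathsf U^\alpha y_*',y_*').
\]
If $\delta\le g/8$, all four points are hits. The outer pairs are u-legs. The middle pair is an s-leg, because both its points lie to the right of the integer. The new legs have size at most $\Lambda\delta$, and their ends satisfy $\|x\|\le4\delta$. Symmetrically, a u-leg whose ends are not past mates is cut at a time $m\le-1$, and is split by means of $\mathsf S^\alpha$.

Fix integers $k\ge3$ and $2\le M\le k$, and a number $r\le1/32$. A \emph{move} of duration $|m|$ takes a hit $y$ to $T^my$, $\mathsf U^\alpha T^my$ or $\mathsf S^\alpha T^my$, where $|m|\le kN$ and $\alpha=g\Lambda^{-i}$ with $0\le i\le k$. Both $T^my$ and the resulting point must be hits. Let
\[
\Omega'=\{y\in\Sigma\colon\|x_m\|\le4rg\lambda^{-|m|}\text{ for some }|m|>MN\}.
\]
We use two schemes.
\begin{itemize}
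\item In the \emph{short scheme} $d=1$, and $\cN(z)$ consists of $z$ and the points obtained from it by one move of duration at most $MN$. A hit is \emph{forbidden} if it is not $k$-good or lies in $\Omega\cup\Omega'$.
\item In the \emph{long scheme} $d=\lceil k/(M-1)\rceil$, and $\cN(z)$ consists of the points obtained from $z$ by at most $d$ moves of total duration at most $2kN$. A hit is \emph{forbidden} if it is not $k$-good or lies in $\Omega$.
\end{itemize}
In either scheme, $z$ is \emph{admissible} if $\cN(z)$ contains no forbidden point. We put $\Psi(z)=3^{d+1}\max_{\cN(z)}\psi_k$.

\begin{lemma}\label{chain}
If admissible hits $z,z'$ differ by $\alpha\mathbf e_u$ or $\alpha\mathbf e_s$ with $|\alpha|\le rg$, then $|H(z)-H(z')|\le\Psi(z)+\Psi(z')$.
\end{lemma}

\begin{proof}
The pair $(z,z')$ is a leg, unless it is parallel to $\mathbf e_s$ and straddles $x=0$. In that case we treat it as an s-leg cut at time $m=0$. We split the leg if it is cut, then split those of the new legs that are cut, and so on. We show by induction that at most $d$ generations of splitting occur, and that all ends of legs lie in $\cN(z)\cup\cN(z')$.

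Consider a leg obtained after $n\ge0$ splittings, with cut times $m_1,\dots,m_n$. Suppose that it is cut at time $m_{n+1}$, with size $\delta$ at the cut. By induction its size is at most $3rg$ and its ends are not forbidden. As they lie outside $V_k$, we have $|m_{n+1}|<kN$ and $\delta>g\Lambda^{-k}$. If $n\ge1$, then its ends satisfy $\|x\|\le4rg$ and lie outside $\Omega$, so $|m_{n+1}|>MN$. Thus
\[
g\Lambda^{-k}<\delta\le rg\,\Lambda^n\lambda^{-|m_1|-\dots-|m_{n+1}|}\le rg\,\Lambda^{-(M-1)n}.
\]
Hence $\delta\le rg$, and the new ends are obtained from the old ones by one move. Moreover, $n<k/(M-1)$, and the total duration is less than $(k+n)N\le2kN$. This completes the induction in the long scheme. In the short scheme the ends also avoid $\Omega'$, so $|m_{n+1}|\le MN$, which forces $n=0$.

In total there are at most $3^{d+1}/2$ legs. For a leg that is not cut we use Lemma~\ref{mates}. For a leg that is cut, passing from an end $y$ to $T^my$ changes $H$ by at most $\psi_k(y)$. The triangle inequality completes the proof.
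\end{proof}

Suppose that $\cN(z)\subset\cZ\subset\Sigma_k$ for all $z$ in a set $R$. Then for every function $\phi\ge0$
\begin{equation}\label{mult}
\int_R\ \sum_{y\in\cN(z)}\phi(y)\,d\mu(z)\le(Ck^7)^d\int_\cZ\phi\,d\mu .
\end{equation}
Indeed, each move is given by an area preserving bijection. Given the result of a move, there are $2k+3$ possibilities for the point $T^my$. For each of them, Proposition~\ref{speed} leaves at most $Ck^6$ values of $m$ with $y\in\Sigma_k$. Iterating this bound gives \eqref{mult}.

\subsection{Level sets}\label{sslevel}
Fix a marker $a$ and $A\ge1$. Let $R=R(a,A)$ and $R^*=R(a,A+1)$, and write $\mu_R=\mu/\mu(R)$. For $i\ge1$ let $s_i$ be the smallest number with $\mu_R(R\cap\{H>s_i\})\le2^{-i}$. Thus $s_1$ is the smallest median of $H$ on $R$.

\begin{lemma}\label{level}
In either scheme, suppose that $\cN(z)\subset\cZ_k(a)$ for all $z\in R^*$. Let $\varepsilon$ be the $\mu_R$-measure of the set of inadmissible points of $R^*$. If $r\le2^{-i/2}$ and $\varepsilon\le c_Ar2^{-i/2}$, then
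\[
s_{i+1}-s_i\le C_A\,r^{-1}(Ck^7)^d\,e_k(a).
\]
\end{lemma}

\begin{proof}
Let $E=R\cap\{H\ge s_{i+1}\}$ and $F=R\cap\{H\le s_i\}$. Divide $R$ into equal rectangles similar to $R$, of relative area between $2^{1-i}$ and $2^{2-i}$. The set $F$ fills at least half of each of them. Averaging over the differences of points of one small rectangle, we find such a difference $\bw$ for which $E'=E\cap(F-\bw)$ has $\mu_R(E')\ge\mu_R(E)/8\ge2^{-i-4}$.

Choose $n\le C_A2^{-i/2}/r$ so that $\bw/n=\alpha\mathbf e_u+\beta\mathbf e_s$ with $|\alpha|,|\beta|\le rg$. For $z\in E'$, the points $z_l=z+l\bw/n$, $0\le l\le n$, lie in $R$. For $l<n$, at least one of the corners $z_l+\alpha\mathbf e_u$, $z_l+\beta\mathbf e_s$ lies in $R^*$. Indeed, if $\alpha\beta\ge0$, then their $x$ coordinates lie between those of $z_l$ and $z_{l+1}$. Otherwise one of the two displacements points toward $x=0$.

The points $z_l$ and the corners are $3n+1$ fixed translates of $z$. Remove $z$ from $E'$ if one of them is an inadmissible point of $R^*$. If $c_A$ is small, at least half of $E'$ remains. On the remaining set, Lemma~\ref{chain} bounds $s_{i+1}-s_i\le H(z)-H(z+\bw)$ by twice the sum of $\Psi1_{R^*}$ over these translates. Taking $L^2$ norms gives
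\[
s_{i+1}-s_i\le Cn2^{i/2}\Bigl(\int_{R^*}\Psi^2\,d\mu_R\Bigr)^{1/2}.
\]
It remains to apply \eqref{mult} with $\phi=\psi_k^2$.
\end{proof}

The lemma applies to $-H$ as well.

\subsection{Arbitrary markers}
We use the short scheme with a large $M\ge A+2$, $k=M^4$ and $r=e^{-k/8}$. By Proposition~\ref{speed}, for $z\in R^*$ both $|\xi-\xi(a)|$ and $\dep$ are at most $CM$ on $\cN(z)$. So these sets lie in $\cZ_k(a)$ and are covered by $CM^2$ boxes. On each of these boxes Lemma~\ref{two} applies with $J\le CM^3$. By Lemma~\ref{one}, the relative measure of $\Omega'$ in such a box is at most $Cr\sum_{t\ge M}t^5\Lambda^{-t}$. Now \eqref{good} and \eqref{mult} give
\[
\varepsilon\le CM^C\bigl(e^{-k/4}+re^{-M/2}+e^{CM^3}r^2\bigr).
\]
Thus $\varepsilon/r\to0$ as $M\to\infty$, uniformly in $a$ and $K$. For any given $i$, Lemma~\ref{level} therefore applies with some $M=M(A,i)$, and
\begin{equation}\label{fixed}
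s_{i+1}-s_i\le C_{A,i}\,e(a).
\end{equation}
The same holds for $-H$. The set $R(a,1)$ occupies a fraction $1/A$ of $R$, so $\fm(a)$ is within $C_Ae(a)$ of every median of $H$ on $R$. In particular, for every marker,
\begin{equation}\label{weak}
|H-\fm(a)|\le Ce(a)\quad\text{on $R(a,5)$, off a set of relative measure $1/100$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{poin}(b)]
If $|a'-a|\le K$, then $R(a',1)$ is one fifth of $R(a,5)$, and the claim follows from \eqref{weak}.

Otherwise $[a,a']=I_\rho$ is a wide gap. The set
\[
E=\{0<x<g/2,\ \ a'-2K<p<a'-K\}
\]
is one twentieth of $R(a',5)$. Its velocities are more than $K/2$ away from all other gaps, so the excursions starting in $E$ have slope $\rho$. They have $\zeta_0>0$ and $w_0\ge Z-10\ge3Z/4$. By Proposition~\ref{exc}(c), $\ell\ge2$. By Proposition~\ref{exc}(b), they end in $R(a,5)$.

The return map to $\Sigma$ is injective and preserves area, and it changes $H$ by at most $\psi_3$. By Chebyshev's inequality, $\psi_3\le Ce(a')$ on $R(a',5)$, off a set of relative measure $1/100$. Hence some excursion starting in $E$ satisfies this bound and also satisfies \eqref{weak} at both ends. The claim follows.
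\end{proof}

\subsection{Regular markers}
\begin{proof}[Proof of Proposition~\ref{poin}(c)]
We work on $R=R(a,2A)$. For large $i$ we use the long scheme with
\[
k=4i,\qquad M=\lceil k^{1/10}\rceil+1,\qquad r=2^{-3i/5}.
\]
Then $d\le k^{9/10}+1$ and $e^{-k/4}\le r^2$. By Proposition~\ref{speed}, $|\xi-\xi(a)|\le Ck$ on $\cN(z)$ for $z\in R^*$. By regularity, in any range $|\xi-\xi(a)|\le Ck$ all gaps have $qh\ge c_Ak^{-3/5}$. So the depth there is at most $C_Ak^{3/5}$, and all excursions last at least $c_ANk^{-3/5}$.

It follows that, for large $i$, the sets $\cN(z)$ lie in $\cZ_k(a)$ and are covered by $Ck^2$ boxes. On each of these boxes Lemma~\ref{two} applies with $J\le C_Ak^{7/10}$. The factors $(Ck^7)^d$, $\Lambda^{2M}$ and $2^J$ are all $e^{o(i)}$, where $o(i)$ depends only on $A$. Therefore $\varepsilon\le e^{o(i)}r^2$, and Lemma~\ref{level} applies for $i\ge i_0(A)$. Together with \eqref{fixed}, this gives
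\[
s_i-\fm(a)\le C_A2^{2i/3}e(a)\qquad\text{for all }i\ge1 .
\]
The same argument applies to $-H$. So the decreasing rearrangement of $|H-\fm(a)|$ on $(R,\mu_R)$ is at most $C_Ae(a)t^{-2/3}$, and
\[
\int_E|H-\fm(a)|\,d\mu\le C_Ae(a)\,\mu(R)^{2/3}\mu(E)^{1/3}\le C_Ae(a)K\mu(E)^{1/3}.
\]
Finally, $|\Delta|\le\psi_k$ for every $k$. Taking $k=k(A)$ with $R\subset\cZ_k(a)$, we get
\[
\int_E|\Delta|\,d\mu\le C_Ae(a)K^{3/4}\mu(E)^{1/2}\le C_Ae(a)K\mu(E)^{1/3}.\qedhere
\]
\end{proof}

\section{Passage to the limit}\label{slim}

\subsection{The flux identity}

\begin{lemma}\label{flux}
Let $\rho<\rho'\le\rho+1$ be rational. Let $E^+$ and $E^-$ be the sets of hits at which upcrossings and downcrossings of $(\rho,\rho')$ end. Then $\mu(E^\pm)=\Phi(\rho,\rho')$ and
\[
D=\int_{E^+}H\circ T\,d\mu-\int_{E^-}H\circ T\,d\mu .
\]
\end{lemma}

\begin{proof}
For $j\in\Z$, consider the latest excursion that was completed at a negative time and has slope outside $(\rho+j,\rho'+j)$. It exists almost surely by ergodicity, since the slopes in $\rho+\Z$ have positive probability by Lemma~\ref{conv}. Let $\theta_j=1$ if its slope is at least $\rho'+j$, and $\theta_j=0$ otherwise. Then $\theta_j$ is constant on the leaves $W_0$, $\theta_j(x,p)=\theta_0(x,p-j)$, and $\theta_0\circ T-\theta_0=1_{E^+}-1_{E^-}$.

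The slope of the last completed excursion lies in at most one of the intervals $(\rho+j,\rho'+j)$, and it determines $\theta_j$ for all the others. Hence $\theta_j=1_{\{j<\eta\}}$ for an integer valued function $\eta$. By Lemma~\ref{chord}, this slope differs from $p$ by a bounded amount. So $\eta-p$ is a bounded function on $\Tor$. Put $\eta'=\eta\circ T-\eta$. Then
\[
\mu(E^+)-\mu(E^-)=\int_\Tor\eta'\,d\mu=K\int_\Tor s\,d\mu=0 .
\]

The function $F=H-\eta$ belongs to $L^2(\Tor)$ and is $\cF_0$-measurable, so it is orthogonal to $\Delta$. Squaring $F\circ T=F+\Delta-\eta'$ and integrating, we get
\begin{align*}
D=\tfrac12\int_\Tor\Delta^2\,d\mu&=\int_\Tor\bigl(H\circ T-\eta-\tfrac12\eta'\bigr)\eta'\,d\mu\\
&=\sum_j\int_{0\le p<1}\bigl(H\circ T-j-\tfrac12\bigr)(\theta_j\circ T-\theta_j)\,d\mu .
\end{align*}
The last sum is the integral of $(H\circ T-\frac12)(1_{E^+}-1_{E^-})$ over the cylinder.
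\end{proof}

\subsection{Order of magnitude}
Put $a_j=P(\rho_j)$ and $\fm_j=\fm(a_j)$, and recall \eqref{kappa}. The interval $[a_j,a_{j+1}]$ contains at most $C(a_{j+1}-a_j)/K$ markers. By Proposition~\ref{poin}(a,b) and the Cauchy--Schwarz inequality, every set $\cJ\subset\{0,\dots,n_K-1\}$ satisfies
\begin{equation}\label{incr}
\sum_{j\in\cJ}|\fm_{j+1}-\fm_j|\le C\,\frac\kappa K\Bigl(\sum_{j\in\cJ}(a_{j+1}-a_j)\Bigr)^{1/2}.
\end{equation}
For the full period the left side is at least one, and the sum on the right equals one. Hence $\kappa\ge cK$, that is, $D\ge cK^{5/2}$.

Let $A\ge100$. We call $j$ \emph{typical} if $a_j$ is $A$-regular and $e(a_j)\le A\kappa$. The proportion of indices that are not typical is at most $CA^{-2}$. For the second condition this follows from Proposition~\ref{poin}(a). For the first, a gap can spoil the regularity of a marker only if $qh<1/A$ and the marker is within $\xi$-distance $(Aqh)^{-5/3}$ of it. So the number of spoiled markers in a period is at most
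\[
C\sum_{q<1/(Ah)}q\,(Aqh)^{-5/3}\le C(Ah)^{-2}.
\]

Let $j$ and $j+L$ be typical, with $L\le n_K$, and apply Lemma~\ref{flux} to $(\rho_j,\rho_{j+L})$. The last two excursions of an upcrossing share a hit, and their slopes are $<\rho_{j+L}$ and $\ge\rho_{j+L}$. By Proposition~\ref{exc}(a), the gap of the last one is within $K$ of $a_{j+L}$. By regularity its length is at most $AK$. Hence $E^+\subset R(a_{j+L},2A)$. Similarly, $E^-\subset R(a_j,2A)$. With $\Phi=\Phi(\rho_j,\rho_{j+L})$, Proposition~\ref{poin}(c) now gives
\begin{equation}\label{local}
\bigl|D-\Phi\,(\fm_{j+L}-\fm_j)\bigr|\le C_A\,\kappa K\Phi^{1/3},\qquad\Phi\le C_AK^{3/2}.
\end{equation}

Take $L=1$ and let $A$ be a large absolute constant. By \eqref{incr}, the mean of $|\fm_{j+1}-\fm_j|$ over a period is at most $C\kappa$. So there is an index $j$ for which $j$ and $j+1$ are typical and $|\fm_{j+1}-\fm_j|\le C\kappa$. Then \eqref{local} gives $D\le C\kappa K^{3/2}$. We have proved that
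\begin{equation}\label{order}
cK^{5/2}\le D\le CK^{5/2},\qquad\kappa\asymp K.
\end{equation}

\subsection{Convergence of the fluxes}

\begin{lemma}\label{limflux}
Fix $L$, and let $j$ be uniformly distributed over a period. Then $K^{-3/2}\Phi(\rho_j,\rho_{j+L})$ converges in distribution as $K\to0$.
\end{lemma}

\begin{proof}
The gaps of the first and the last excursion of an upcrossing are within $K$ of $a_j$ and $a_{j+L}$, respectively. Since $|I_{\rho_i}|\ge K/2$, all slopes in an upcrossing lie in $[\rho_{j-3},\rho_{j+L+4})$. Put
\[
\boldsymbol\gamma=(\gamma_i)_{-3\le i\le L+4},\qquad\gamma_i=hq_{j+i}.
\]
Over a period, the pairs of consecutive denominators run once through the coprime pairs with $q,q'\le N<q+q'$. After division by $N$ they become uniformly distributed in a triangle. The later denominators are given by $q_{i+1}=\lfloor(N+q_{i-1})/q_i\rfloor q_i-q_{i-1}$. After scaling, this is a fixed piecewise linear area preserving map of the triangle, see \cite{BCZ}. Hence $\boldsymbol\gamma$ converges in distribution in $(0,\infty)^{L+8}$.

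A fraction in $[\rho_{j+i},\rho_{j+i+1})$ is a mediant of the two ends with coprime integer weights $\alpha\ge1$, $\beta\ge0$. We label it by $(i,\alpha,\beta)$. The order of the labels does not depend on $K$ or $j$, and the fraction has $\gamma=\alpha\gamma_i+\beta\gamma_{i+1}$. Since $P$ increases by jumps only, $(c_\rho-a_j)/K$ is a series in the terms $1/(e^\gamma-1)$ with fixed coefficients, bounded by one. It converges locally uniformly in $\boldsymbol\gamma$, so it is a continuous function of $\boldsymbol\gamma$.

On $\Sigma$ we use the coordinates $2x/g$ and $4(v-a_j)/K$. The measure $\mu$ is the area in these coordinates multiplied by $gK/8\sim K^{3/2}/16$. The \emph{type} of an excursion consists of the label of its slope, the number $\ell$, and the signs $\sigma_i$. Fix a finite string of types. By \eqref{red} and Lemma~\ref{conv}, the hits followed by this string form a bounded convex polygon. It is defined by finitely many nonconstant affine inequalities whose coefficients are continuous functions of $\boldsymbol\gamma$ alone. So its area is continuous in $\boldsymbol\gamma$. The scaled flux $8\Phi/(gK)$ is the sum of these areas over the strings that are upcrossings.

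It remains to bound the tail of this sum. For a given type, the map $(\zeta_0,w_0)\mapsto(\zeta_0,\zeta_\ell)$ has Jacobian $\sinh(\ell\gamma)$, and the intermediate signs are all equal. So the initial hits of the excursions with a given slope and a given $\ell$ have area at most $8/\sinh(\ell\gamma)$. These bounds are summable over the labels and over $\ell$, locally uniformly in $\boldsymbol\gamma$. Let $S$ be their sum. Distinct upcrossings of one orbit have no excursion in common, and the return map preserves area. Therefore the strings longer than $n$ contribute at most $S/n$. The strings that contain a type outside a given finite set contribute at most the corresponding tail of $S$.

Thus the scaled flux is approximated by an increasing sequence of continuous functions of $\boldsymbol\gamma$, uniformly in $K$ and $j$ as long as $\boldsymbol\gamma$ stays in a compact set. The lemma follows.
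\end{proof}

\subsection{Proof of Theorems~\ref{main} and \ref{ohm}}
Summing the lengths of the gaps between $a_j$ and $a_{j+1}$, and using $q_j+q_{j+1}>N$, we find
\[
a_{j+1}-a_j\le\frac K{hq_{j+1}}+2K\sum_{\alpha,\beta\ge1}e^{-h(\alpha q_j+\beta q_{j+1})}\le\frac C{N\min(q_j,q_{j+1})}.
\]
Each value $q$ of the minimum occurs at most $2q$ times in a period. So the sum of the left side over $j\in\cJ$ is at most $C|\cJ|^{1/2}/N$. By \eqref{incr} and \eqref{order},
\[
\sum_{j\in\cJ}|\fm_{j+1}-\fm_j|\le C\bigl(|\cJ|/n_K\bigr)^{1/4}.
\]
Let $j$ be uniformly distributed over a period, and put
\[
X=\frac{n_K}L\,(\fm_{j+L}-\fm_j),\qquad Y=\frac{n_KD}{L\,\Phi(\rho_j,\rho_{j+L})}.
\]
Then $\E X=1$. The last estimate shows that the variables $X$ are uniformly integrable, uniformly in $K$ and $L$.

If $j$ and $j+L$ are typical, then \eqref{local} and \eqref{order} show that $\Phi>0$ and
\[
|X-Y|\le C_AL^{-1/3}Y^{2/3},\qquad\text{hence}\qquad|X-Y|\le C_AL^{-1/3}(1+|X|).
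\]
This holds with probability at least $1-CA^{-2}$, and $A$ is arbitrary. By uniform integrability,
\[
\lim_{B\to\infty}\ \limsup_{L\to\infty}\ \limsup_{K\to0}\ \bigl|\E\min\{B,Y\}-1\bigr|=0 .
\]

Let $D_*$ be any limit point of $K^{-5/2}D(K)$ as $K\to0$. By \eqref{order}, $0<D_*<\infty$. Along the corresponding sequence, Lemma~\ref{limflux} and $Kn_K\to3/\pi^2$ give
\[
\E\min\{B,Y\}\to D_*\,\E\min\Bigl\{\frac B{D_*},\frac3{\pi^2L\varphi_L}\Bigr\}.
\]
So the formula of Theorem~\ref{ohm} holds for this $D_*$. The laws of the variables $\varphi_L$ do not depend on the sequence, so the formula determines $D_*$. Hence the limit point is unique, and both theorems are proved. \qed

\section{Open problems}

\subsection{The constant and the error term}
We have no closed formula for $D_*$, and our proof gives no rate of convergence in Theorem~\ref{main}. A rate would require a quantitative form of Lemma~\ref{limflux}.

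\subsection{Nonlinear kicks}
The same exponent is expected when $s$ is replaced by a piecewise smooth function with mean zero and positive derivative. Our arguments use linearity in the reduced equations \eqref{red} and in the fact that all leaves are parallel, so they do not cover that case.

\appendix
\section{The corrected momentum}

Here we prove Proposition~\ref{corr}. The parameter $K$ is fixed, and constants may depend on it. We regard $s=s(x)$ as a function on $\Tor$. Let $G=s\circ T^n$ and $F=\sgn\E_0G$, so that $\|\E_0G\|_{L^1}=\int FG\,d\mu$.

By the invariance of $\mu$, the set where $\dist(x_j,\Gamma)\le\delta\lambda^{-|j|}$ for some $j\in\Z$ has measure at most $C\delta$. Outside this set, for $|\alpha|,|\beta|\le\delta$, we have $F(z+\alpha\mathbf e_u)=F(z)$ and $|G(z-\beta\mathbf e_s)-G(z)|\le\delta$. Therefore
\[
\int F(z+\alpha\mathbf e_u+\beta\mathbf e_s)\,G(z)\,d\mu(z)=\int FG\,d\mu+O(\delta).
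\]
Averaging over $(\alpha,\beta)$ with a smooth kernel replaces $F$ by a function of $C^1$ norm at most $C/\delta$. At the cost of another error $O(\delta)$, we replace $s$ by a function of mean zero and $C^1$ norm at most $C/\delta$. Then \eqref{mix} gives
\[
\|\E_0(s\circ T^n)\|_{L^1}\le C(\delta+\vartheta_K^n\delta^{-2}).
\]
With $\delta=\vartheta_K^{n/3}$ this decays exponentially. So does the $L^2$ norm, because $s$ is bounded. We can thus define
\[
H=\E_0p+K\sum_{n\ge0}\E_0(s\circ T^n).
\]
The leaves have bounded length, so $H-p\in L^2(\Tor)$. We have $H\circ T=\E_1p_1+K\sum_{n\ge1}\E_1(s\circ T^n)$, and hence $\E_0(H\circ T)=H$.

The functions $\Delta\circ T^j$ are therefore orthogonal. The difference between $p_n-p_0$ and $\sum_{j<n}\Delta\circ T^j$ is bounded in $L^2(\Tor)$. So the limit defining $D$ exists, and $2D=\int_\Tor\Delta^2\,d\mu$. \qed

\end{document}
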